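\documentclass[11pt]{amsart}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Ob}{\overline{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\sur}{\mathsf{s}}
\newcommand{\ct}{\mathsf{x}}
\newcommand{\pp}{\mathsf{p}}
\newcommand{\Var}{\operatorname{Var}}
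\newcommand{\dist}{\operatorname{dist}}
\newcommand{\eps}{\varepsilon}

\title[Random Strings in Non-Convex Domains]{On Skorokhod Problems for Random Strings in Non-Convex Domains}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{60H15, 31C25, 60H07, 60J55, 46G10}
\keywords{Stochastic heat equation, reflection, non-convex domains, integration by parts formulas, vector measures of bounded variation, pathwise uniqueness}

\begin{document}

\begin{abstract}
We solve the $\R^d$-valued stochastic heat equation on the unit interval, driven by space-time white noise and reflected at the boundary of a bounded domain $O$ which need not be convex. For every Lipschitz domain, we prove an integration by parts formula (IbPF) for the Brownian bridge conditioned to stay in $O$ and represent its boundary term by a vector measure of bounded variation. This gives a Skorokhod decomposition of the associated diffusion, with reflection along the classical normal. By approximation, a decomposition also exists in rougher domains whose Poisson kernels satisfy an $L^2$-bound. If a Lipschitz domain satisfies the uniform exterior ball condition of Lions--Sznitman and Saisho, for instance if it is of class $C^{1,1}$, we show that the equation has a unique global strong solution for every continuous initial string. This solution is strong Feller, and its ergodic invariant measures are indexed by the fundamental group of the domain. Well-posedness was previously known for convex domains.
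\end{abstract}

\maketitle

\section{Introduction}
The vector-valued stochastic heat equation was proposed by Funaki \cite{Fun83} as a model for an elastic string subject to thermal noise. Confining the string to a domain $O\subset\R^d$ with $0\in O$ leads to the Skorokhod problem
\begin{equation}\label{eq:spde}
\partial_t u=\tfrac12\partial_x^2u+\dot W+\eta,\qquad u_t(x)\in\Ob,\qquad u_t(0)=u_t(1)=0 .
\end{equation}
Here $x\in[0,1]$, $\dot W$ is an $\R^d$-valued space-time white noise, and $\eta$ is a vector measure which lives on the set $\{(t,x)\mid u_t(x)\in\partial O\}$ and points in the inward normal direction. For a half-line, \eqref{eq:spde} is the equation of Nualart and Pardoux \cite{NP92}. Zambotti \cite{Zam02} described its reflection measure by means of an integration by parts formula (IbPF).

For a single Brownian particle, the corresponding theory was built in three stages. Tanaka \cite{Tan79} treated convex domains. Lions and Sznitman \cite{LS84} and Saisho \cite{Sai87} proved strong well-posedness in non-convex domains with uniform exterior balls. Bass and Hsu \cite{BH90} obtained the Skorokhod decomposition in Lipschitz domains.

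For strings, well-posedness has remained at the first stage, see Bounebache \cite{Bou11} and Zhang \cite{Zha11}. Convexity makes the reflection term monotone and the invariant measure log-concave. Both properties are lost as soon as the string has to move around an obstacle. What is known beyond convexity starts from the invariant measure. Hariya \cite{Har06} proved an IbPF for the Brownian bridge restricted to a smooth domain. Together with \cite{RZZ12}, it yields weak solutions of \eqref{eq:spde} in such domains for almost every initial string. Hino and Uchida \cite{HU08} showed, under conditions of exterior ball type, that the set of paths in $O$ has finite perimeter, and they studied the reflecting Ornstein--Uhlenbeck process of Malliavin calculus on this set. To our knowledge, uniqueness for \eqref{eq:spde} and existence for a prescribed initial string have been open for non-convex $O$, even for an annulus. The same applies to the Skorokhod decomposition in a general Lipschitz domain. This paper settles these problems.

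Our starting point is an idea of Grothaus and Renner \cite{GR26}. They pin the Brownian bridge at a point $x$, integrate over $x$, and in this way recognize the singular term of an IbPF as an $H^{-1}$-valued vector measure of bounded variation. The theory of \cite{RZZ12} then turns this vector measure into a Skorokhod decomposition. In their scalar setting, the variation is controlled by the Gaussian density of the bridge at $x$. In ours, the bridge is pinned at a point of $\partial O$, the Gaussian density is replaced by a product of two exit densities, and the variation is controlled by the $L^2$-norm of the Poisson kernel of $O$.

\medskip

Let $\mu$ be the law of the standard Brownian bridge in $\R^d$, and let $\nu$ be $\mu$ conditioned to stay in $O$. The process we study is associated with the Dirichlet form
\begin{equation*}
\mathcal E(F,G)=\frac12\int (DF,DG)\,d\nu ,
\end{equation*}
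where $D$ is the gradient in $L^2((0,1);\R^d)$.

Our first result, Theorem \ref{thm:repr}, holds for every bounded Lipschitz domain. It is the IbPF
\begin{equation}\label{eq:ibpintro}
\E_\nu[\partial_hF]+\E_\nu[F\,(h'',\cdot)]=-\int F(z)\;h(\ct(z))\cdot n\big(z(\ct(z))\big)\,S(dz).
\end{equation}
Here $n$ is the inward unit normal, and $S$ is an explicit finite measure on paths which touch $\partial O$ at exactly one parameter $\ct(z)$. It follows that the associated diffusion solves \eqref{eq:spde} with
\begin{equation*}
\eta(dt,dx)=\tfrac12\, n(u_t(x))\,\delta_{\ct(u_t)}(dx)\,dL_t ,
\end{equation*}
where $L$ is the additive functional with Revuz measure $S$, see Theorem \ref{thm:decomp}. As in \cite{GR26}, a uniform bound on the variation survives approximation. This gives a Skorokhod decomposition in certain domains whose boundary is not even rectifiable, see Theorem \ref{thm:rough}.

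Our main result, Theorem \ref{thm:main}, concerns bounded Lipschitz domains which satisfy the exterior ball condition (E) of Subsection \ref{sec:geom}. It states that \eqref{eq:spde} has a pathwise unique global strong solution for \emph{every} continuous initial string, and that the law of $u_t$ depends continuously on the initial string in total variation. As $t\to\infty$, this law converges in total variation to $\nu$ conditioned on the homotopy class of the initial string, see Corollary \ref{cor:erg}. In contrast to the convex case, there can thus be infinitely many ergodic invariant measures.

The proof of uniqueness rests on the following observation. The failure of monotonicity produces a linear potential which is a multiple of the total variation $|\eta|$. The heat potential of $|\eta|$ is bounded by the oscillation of the solution, so it is small on short time intervals and can be absorbed, as in Khas'minskii's lemma \cite{Kha59}. These pathwise estimates are only local in time. Global existence comes from the Skorokhod decomposition, which provides it for $\nu$-almost every initial string. We then reach all initial strings with a coupling by change of measure in the spirit of \cite{ATW06}. For this use of the strong Feller property, compare \cite{HM18}.

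\medskip

The remaining sections are organized in the following way.
\begin{itemize}
\item Section 2 fixes the notation and states the results we quote on BV functions and Lipschitz domains.
\item Section 3 introduces the diffusion and shows that it is jointly continuous in time and space.
\item Section 4 derives the IbPF for products of point evaluations.
\item Section 5 represents the boundary term by a vector measure and proves the Skorokhod decompositions.
\item Section 6 proves strong well-posedness and determines the invariant measures.
\end{itemize}

\section{Preliminaries}
Throughout, $d\ge2$ and $O\subset\R^d$ is a bounded connected open set with $0\in O$.

\subsection{Path Spaces and Bounded Variation}
Let $H=L^2((0,1);\R^d)$ with scalar product $(\cdot,\cdot)$. Let $C_0$ be the space of continuous paths $[0,1]\to\R^d$ which vanish at both endpoints, with the supremum norm $\|\cdot\|$. We regard $C_0$ as a Borel subset of $H$. For $w:[0,T]\to C_0$ we write $\|w\|_T=\sup_{t\le T}\|w_t\|$. Set
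\begin{equation*}
\Gamma=\{z\in C_0\mid z([0,1])\subset O\},\qquad \cC=\{z\in C_0\mid z([0,1])\subset\Ob\},\qquad \nu=\mu(\,\cdot\mid\Gamma).
\end{equation*}

The operator $A=-\frac12\,d^2/dx^2$ on $H$ has domain $D(A)=H^2\cap H^1_0$, and $\mu$ is the centered Gaussian measure with covariance $\frac12A^{-1}$. The semigroup $e^{-tA}$ is a strongly continuous contraction semigroup on $C_0$. We denote its kernel by $g_t(x,x')$ and also apply it to scalar functions. We equip $H_0^1$ with the norm $\|h'\|_H$ and use the Gelfand triple $H^1_0\subset H\subset H^{-1}$. For a unit vector $v\in\R^d$, the norm of $v\delta_x$ in $H^{-1}$ is $\sqrt{x(1-x)}$.

For $G=\sum_{j\le m}F_jh_j$ with $F_j\in C_b^1(H)$ and $h_j\in D(A)$, put
\begin{equation*}
D^*G=-\sum_{j\le m}\big(\partial_{h_j}F_j+F_j\,(h_j'',\cdot)\big).
\end{equation*}
For a bounded Borel function $\rho\geq0$, let $\Var(\rho)$ be the supremum of $\int D^*G\,\rho\,d\mu$ over all such $G$ with $\|G(z)\|_{H^1_0}\le1$ for all $z$. Fix an orthonormal basis of eigenvectors of $A$. One says that $\rho$ satisfies the \emph{ray Hamza condition} if, for each basis vector $e$ and each $z\in H$, the function $s\mapsto\rho(z+se)$ vanishes a.e.\ outside the set of points near which its reciprocal is integrable. The following is contained in \cite[Theorems 2.2, 3.1 and 3.2]{RZZ12}.

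\begin{theorem}[BV Functions and Skorokhod Decompositions]\label{thm:rzz}
Let $\rho$ be a bounded probability density with respect to $\mu$ which satisfies the ray Hamza condition.
\begin{enumerate}
\item The form $\frac12\int(DF,DG)\rho\,d\mu$ on $C_b^1(H)$ is closable. Its closure is a quasi-regular local Dirichlet form, associated with a conservative diffusion $(u_t,P_z)$ on the support of $\rho\mu$ in $H$.
\item We have $\Var(\rho)<\infty$ if and only if there are a finite measure $|\sigma|$ on $H$ and a Borel map $n_\sigma:H\to H^{-1}$, of norm one $|\sigma|$-a.e., such that
\begin{equation*}
\int D^*G\,\rho\,d\mu=\int\langle G,n_\sigma\rangle\,d|\sigma|
\end{equation*}
for all $G$ as above. The vector measure $\sigma=n_\sigma|\sigma|$ is then unique, and $\Var(\rho)=|\sigma|(H)$.
\item In this case $|\sigma|$ is the Revuz measure of a positive continuous additive functional (PCAF) $L^{|\sigma|}$. For quasi-every $z$ there is a cylindrical Wiener process $W$ under $P_z$ such that, for $h\in D(A)$, almost surely for all $t\geq0$,
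\begin{equation}\label{eq:rzz}
(u_t-z,h)=\frac12\int_0^t(u_s,h'')\,ds+W_t(h)+\frac12\int_0^t\langle h,n_\sigma(u_s)\rangle\,dL^{|\sigma|}_s .
\end{equation}
\end{enumerate}
\end{theorem}

Results from \cite{FOT11} are applied to this form through the transfer method of \cite[Chapter VI]{MR92}.

\subsection{Lipschitz Domains and Exterior Balls}\label{sec:geom}
Suppose that $O$ is Lipschitz, i.e.\ near each boundary point it is the strict epigraph of a Lipschitz function in suitable coordinates. Let $\sur$ be the surface measure. Let $\partial^*O$ be the set of boundary points at which the graph is differentiable. It has full $\sur$-measure, and the inward unit normal $n$ is defined on it.

For $p\in\partial O$, let $N(p)$ be the set of unit vectors $v$ for which there is a constant $c$ with
\begin{equation}\label{eq:prox}
(p-y)\cdot v\le c\,|p-y|^2\quad\text{for all }y\in\Ob .
\end{equation}
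In Section 6 we assume the following.
\begin{itemize}
\item[(E)] The set $N(p)$ is non-empty for all $p\in\partial O$. There is $c_0>0$ such that \eqref{eq:prox} holds with $c=c_0$ for all $p\in\partial O$ and $v\in N(p)$.
\end{itemize}
This is condition (A) of \cite{Sai87}. It holds for all bounded $C^{1,1}$ domains and all bounded convex domains. Under (E) we have $N(p)=\{n(p)\}$ for $p\in\partial^*O$.

\begin{lemma}[A Transversal Field]\label{lem:V}
Let $O$ be Lipschitz. There are $\beta\in(0,1)$ and a field $V\in C_c^\infty(\R^d;\R^d)$ with $|V|\le1$ and $V(0)=0$ such that
\begin{equation*}
V(p)\cdot v\ge2\beta\quad\text{for all }p\in\partial O,\ v\in N(p).
\end{equation*}
Moreover, the support of $\nu$ in $C_0$ is $\cC$.
\end{lemma}
\begin{proof}
Cover $\partial O$ by finitely many charts $U_i\not\ni0$ with vertical unit vectors $e_i$ and a common Lipschitz constant $\Lambda\geq1$. Let $V=\sum_i\chi_ie_i$, where $0\le\chi_i\in C_c^\infty(U_i)$, $\sum_i\chi_i\le1$, and $\sum_i\chi_i=1$ on $\partial O$. For $p\in\partial O\cap U_i$ and $v\in N(p)$, \eqref{eq:prox} shows that $v$ has a non-negative scalar product with every vector of the upward cone of slope $\Lambda$. Hence $e_i\cdot v\ge(1+\Lambda^2)^{-1/2}=:2\beta$.

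Adding the vectors $\eps\chi_i(y)e_i$ one after the other shows that $y+\eps V(y)\in O$ for all $y\in\Ob$, if $\eps>0$ is small. So $z+\eps V\circ z\in\Gamma$ for $z\in\cC$, and $\cC$ is the closure of the open set $\Gamma$. Since $\mu$ has full support in $C_0$, the last claim follows.
\end{proof}

\subsection{Normal Derivatives and Harmonic Measure}
Let $O$ be Lipschitz and let $\cD=\{\phi\in H^1_0(O)\mid\Delta\phi\in L^2(O)\}$, with the graph norm. Multiplication by a function in $C^\infty(\R^d)$ maps $\cD$ continuously into itself. We use two classical facts.

First, by a theorem of Ne\v cas, see \cite[Theorem 4.24]{McL00}, there is a bounded operator $\partial_n:\cD\to L^2(\sur)$ with
\begin{equation}\label{eq:green}
\int_O(\phi\,\Delta f-f\,\Delta\phi)\,dy=\int_{\partial O}f\,\partial_n\phi\,d\sur\qquad\text{for }\phi\in\cD,\ f\in C^\infty(\R^d).
\end{equation}
Second, the Rellich identity holds in the form
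\begin{equation}\label{eq:rellich}
\int_O(\Delta\phi\,\nabla\psi+\Delta\psi\,\nabla\phi)\,dy=-\int_{\partial O}n\;\partial_n\phi\,\partial_n\psi\,d\sur\qquad\text{for }\phi,\psi\in\cD .
\end{equation}
Indeed, for a fixed vector $e$ and functions smooth up to the boundary, one applies the divergence theorem to $\partial_e\psi\,\nabla\phi+\partial_e\phi\,\nabla\psi-(\nabla\phi\cdot\nabla\psi)\,e$. Such functions are dense in the space of $H^1$-functions with Laplacian in $L^2(O)$, trace in $H^1(\partial O)$ and normal derivative in $L^2(\sur)$, see \cite{CD98} and \cite[Appendix A]{MS14}. On $\cD$ the tangential gradients vanish, which gives \eqref{eq:rellich}.

Let $B$ be a Brownian motion in $\R^d$, with law $\Prob_y$ when started at $y$, and let $\tau$ be its exit time from $O$. We denote its time parameter by $x$, since it plays the role of the parameter along the string. Let $P^O_x$ be the semigroup of $B$ killed at $\tau$. Its generator on $L^2(O)$ is $\frac12\Delta$ with domain $\cD$. We write $p_x=p^O_x(0,\cdot)\in\cD$ for its kernel from the origin, and $\pp=p_1(0)>0$. By Dahlberg's theorem \cite{Dah77}, see also \cite{JK81}, the law of $B_\tau$ under $\Prob_0$ has a density $\varpi$ with respect to $\sur$, the Poisson kernel, and
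\begin{equation}\label{eq:dahlberg}
\varpi\in L^2(\sur).
\end{equation}

\section{The Dirichlet Form of the Confined String}
In this section $O$ need not be Lipschitz. Let $\rho=1_\Gamma/\mu(\Gamma)$, so that $\nu=\rho\mu$.

\begin{theorem}\label{thm:form}
The density $\rho$ satisfies the ray Hamza condition. Let $(u_t,P_z)$ be the diffusion of Theorem \ref{thm:rzz}(1). For $\nu$-a.e.\ $z$, the map $t\mapsto u_t$ is $P_z$-a.s.\ continuous from $[0,\infty)$ to $(\cC,\|\cdot\|)$.
\end{theorem}
\begin{proof}
For $e\in C_0$ and $z\in H$, the set $\{s\mid z+se\in\Gamma\}$ is open, and it is empty if $z\notin C_0$. This gives the ray Hamza condition.

Consider the stationary process under $P_\nu=\int P_z\,\nu(dz)$, fix $q\ge2$, and write $\|\cdot\|_q$ for the norm of $L^q(P_\nu)$. Since $\rho$ is bounded,
\begin{equation}\label{eq:space}
\|u_t(x)-u_t(x')\|_q\le C_q|x-x'|^{1/2}.
\end{equation}
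For $h\in H$, the function $(h,\cdot)$ agrees with an element of $C_b^1(H)$ on the bounded support of $\nu$. Its energy measure is $\|h\|_H^2\,\nu$. By the Lyons--Zheng decomposition \cite[Theorem 5.7.1]{FOT11}, $(u_t-u_s,h)$ is half the sum of an increment of a forward and an increment of a backward Brownian motion, each with variance $\|h\|_H^2|t-s|$. Therefore
\begin{equation*}
\|(u_t-u_s,h)\|_q\le C_q\|h\|_H|t-s|^{1/2}.
\end{equation*}
For $0<|t-s|\le1$, take for $h$ a coordinate vector times $1_I/|I|$, where $I\ni x$ is an interval of length $|t-s|^{1/2}$. Together with \eqref{eq:space}, this gives $\|u_t(x)-u_s(x)\|_q\le C_q|t-s|^{1/4}$.

By Kolmogorov's criterion there is a jointly continuous modification. It is indistinguishable from $u$, because both processes are continuous in $H$. It lies in $\cC$ at rational times, and hence at all times. Fubini's theorem transfers this from $P_\nu$ to $P_z$ for $\nu$-a.e.\ $z$.
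\end{proof}

\section{The Integration by Parts Formula}
In this section $O$ is Lipschitz. Fix $0=x_0<x_1<\dots<x_m<x_{m+1}=1$ and $f_1,\dots,f_m\in C^\infty(\R^d)$, and let
\begin{equation}\label{eq:F}
F(z)=\prod_{i=1}^mf_i(z(x_i)),\qquad \partial_hF(z)=\frac{d}{ds}F(z+sh)\Big|_{s=0}.
\end{equation}
For $x\in(x_j,x_{j+1})$, define the forward and backward functions
\begin{align*}
\phi_x&=P^O_{x-x_j}f_jP^O_{x_j-x_{j-1}}\cdots f_1\,p_{x_1},\\
\psi_x&=P^O_{x_{j+1}-x}f_{j+1}P^O_{x_{j+2}-x_{j+1}}\cdots f_m\,p_{1-x_m},
\end{align*}
with $\phi_x=p_x$ if $j=0$ and $\psi_x=p_{1-x}$ if $j=m$. The Markov property of the bridge gives, for bounded Borel $f$,
\begin{equation}\label{eq:markov}
\E_\nu[F\,f(z(x))]=\frac1\pp\int_Of\,\phi_x\psi_x\,dy .
\end{equation}

\begin{theorem}[IbPF for Products]\label{thm:ibp}
The function
\begin{equation*}
b_F(x)=\frac1{2\pp}\int_{\partial O}n\;\partial_n\phi_x\,\partial_n\psi_x\,d\sur
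\end{equation*}
is essentially bounded on $(0,1)$, and for all $h\in D(A)$,
\begin{equation}\label{eq:ibp}
\E_\nu[\partial_hF]+\E_\nu[F\,(h'',\cdot)]=-\int_0^1h(x)\cdot b_F(x)\,dx .
\end{equation}
\end{theorem}

For smooth domains, this is Hariya's formula \cite{Har06}. Our proof needs no pointwise boundary regularity of the heat kernel. We first interpret the normal derivatives as exit densities.

\begin{lemma}[Exit Densities]\label{lem:exit}
\leavevmode
\begin{enumerate}
\item Under $\Prob_0$, the pair $(\tau,B_\tau)$ has the density $k(x,y)=\frac12\partial_np_x(y)$ with respect to $dx\otimes\sur$.
\item On $(0,1)\times\partial O$ we have
\begin{align*}
\E_0\Big[\prod_{i:\,x_i<\tau}f_i(B_{x_i});\ \tau\in dx,\ B_\tau\in dy\Big]&=\tfrac12\partial_n\phi_x(y)\,dx\,\sur(dy),\\
\E_0\Big[\prod_{i:\,1-x_i<\tau}f_i(B_{1-x_i});\ 1-\tau\in dx,\ B_\tau\in dy\Big]&=\tfrac12\partial_n\psi_x(y)\,dx\,\sur(dy).
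\end{align*}
\item If the closed ball of radius $R$ around $0$ lies in $O$, then $k(x,y)\le C_R\,\varpi(y)$ a.e., where $C_R$ depends only on $R$ and $d$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\phi\in\cD$ and $f\in C^\infty(\R^d)$, and write $\E_\phi=\int_O\phi(y)\,\E_y\,dy$. By It\^o's formula and by the heat equation, respectively,
\begin{align*}
\E_\phi[f(B_{x\wedge\tau})]&=\int_Of\phi\,dy+\frac12\int_0^x\!\!\int_O\Delta f\;P^O_s\phi\,dy\,ds,\\
\E_\phi[f(B_x);\,x<\tau]&=\int_Of\phi\,dy+\frac12\int_0^x\!\!\int_Of\,\Delta P^O_s\phi\,dy\,ds .
\end{align*}
Subtracting and using \eqref{eq:green}, we obtain
\begin{equation*}
\E_\phi[f(B_\tau);\,\tau\le x]=\frac12\int_0^x\!\!\int_{\partial O}f\;\partial_nP_s^O\phi\,d\sur\,ds .
\end{equation*}
The Markov property at time $\eps$, with $\phi=p_\eps$ and $\eps\downarrow0$, gives (1). The Markov property at time $x_j$, with $\phi=\phi_{x_j+}\in\cD$, gives the first formula of (2) on $(x_j,x_{j+1})\times\partial O$. The second formula is the first one for the points $1-x_i$.

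For (3), let $\tau_R$ be the exit time from the ball. It has a bounded density, with bound $C_R$ say. By rotational invariance it is independent of $B_{\tau_R}$. By the strong Markov property it is then independent of $(\tau-\tau_R,B_\tau)$. Hence the law of $(\tau,B_\tau)$ is at most $C_R\,dx\otimes\varpi\,\sur$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ibp}]
By Lemma \ref{lem:exit}, both $|\partial_n\phi_x|$ and $|\partial_n\psi_x|$ are bounded by a constant times $\varpi$. So $b_F$ is bounded by \eqref{eq:dahlberg}.

Consider the function $q(x)=\E_\nu[F\,z(x)]$. It is continuous on $[0,1]$ and vanishes at both endpoints. We compute its second derivative. On each interval $(x_j,x_{j+1})$, the maps $x\mapsto\phi_x$ and $x\mapsto\psi_x$ are smooth with values in $\cD$, and they satisfy $\partial_x\phi=\frac12\Delta\phi$ and $\partial_x\psi=-\frac12\Delta\psi$. By \eqref{eq:markov} and integration by parts in $H_0^1(O)$,
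\begin{equation*}
\pp\,q'=\frac12\int_Oy\,(\psi\Delta\phi-\phi\Delta\psi)\,dy=\frac12\int_O(\phi\nabla\psi-\psi\nabla\phi)\,dy=\int_O\phi\,\nabla\psi\,dy .
\end{equation*}
Differentiating again and using \eqref{eq:rellich}, we get
\begin{equation*}
\pp\,q''=\frac12\int_O(\Delta\phi\,\nabla\psi-\phi\,\nabla\Delta\psi)\,dy=\frac12\int_O(\Delta\phi\,\nabla\psi+\Delta\psi\,\nabla\phi)\,dy=-\pp\,b_F .
\end{equation*}

At $x_i$, $1\le i\le m$, the one-sided limits of $\phi$ and $\psi$ exist in $\cD$. They satisfy $\phi_{x_i+}=f_i\phi_{x_i-}$ and $\psi_{x_i-}=f_i\psi_{x_i+}$. Therefore
\begin{equation*}
q'(x_i+)-q'(x_i-)=-\frac1\pp\int_O\phi_{x_i-}\psi_{x_i+}\nabla f_i\,dy=-\E_\nu\Big[\nabla f_i(z(x_i))\prod_{j\ne i}f_j(z(x_j))\Big]=:-J_i .
\end{equation*}
Thus $q''=-b_F\,dx-\sum_iJ_i\delta_{x_i}$ is a finite measure on $(0,1)$. Since $q$ and $h$ vanish at the endpoints,
\begin{equation*}
\E_\nu[F\,(h'',\cdot)]=(h'',q)=-\int_0^1h\cdot b_F\,dx-\sum_ih(x_i)\cdot J_i .
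\end{equation*}
The last sum is $\E_\nu[\partial_hF]$.
\end{proof}

\section{Representation by a Vector Measure}
\subsection{Bridges Pinned at the Boundary}
Let $O$ be Lipschitz. Let $Q_{x,y}$ be a regular conditional law of $(B_s)_{s\le\tau}$ under $\Prob_0$, given $(\tau,B_\tau)=(x,y)$. For $x\in(0,1)$, let $\mu^{x,y}$ be the law of the following path. On $[0,x]$ it is a sample of $Q_{x,y}$, and on $[x,1]$ it is the time reversal of an independent sample of $Q_{1-x,y}$. Define
\begin{equation}\label{eq:S}
S=\frac2\pp\int_0^1\!\!\int_{\partial O}k(x,y)\,k(1-x,y)\,\mu^{x,y}\,\sur(dy)\,dx .
\end{equation}
Let $\cB$ be the Borel set of those $z\in\cC$ which meet $\partial O$ at exactly one parameter $\ct(z)$ and satisfy $z(\ct(z))\in\partial^*O$. By construction, $S$ is carried by $\cB$. For $z\in\cB$ we abbreviate $\mathbf n(z)=n(z(\ct(z)))$, and we set
\begin{equation*}
\sigma(h,E)=\int_{E\cap\cB}h(\ct(z))\cdot\mathbf n(z)\,S(dz)\qquad\text{for }h\in H^1_0\text{ and Borel }E\subset H .
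\end{equation*}

\begin{theorem}[Representation of the Boundary Term]\label{thm:repr}
Let $O$ be a bounded Lipschitz domain. Then $\sigma$ is an $H^{-1}$-valued vector measure of bounded variation, with polar decomposition
\begin{equation}\label{eq:polar}
|\sigma|=\sqrt{\ct(1-\ct)}\;S,\qquad n_\sigma=\frac{\mathbf n\,\delta_{\ct}}{\sqrt{\ct(1-\ct)}} .
\end{equation}
The IbPF \eqref{eq:ibpintro} holds for all $F\in C_b^1(H)$ and $h\in D(A)$. Moreover,
\begin{equation}\label{eq:var}
\Var(\rho)=|\sigma|(H)\le\tfrac12S(\cB)\le\frac{C_R^2}{\pp}\,\|\varpi\|^2_{L^2(\sur)}<\infty .
\end{equation}
\end{theorem}
\begin{proof}
The inequalities in \eqref{eq:var} follow from $x(1-x)\le\frac14$, Lemma \ref{lem:exit}(3) and \eqref{eq:dahlberg}. Since $\|\mathbf n\delta_\ct\|_{H^{-1}}=\sqrt{\ct(1-\ct)}$, the set function $\sigma$ is the Bochner integral of $\mathbf n\delta_\ct$ against the finite measure $S$. This gives \eqref{eq:polar}.

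Let $F$ be as in \eqref{eq:F}. The two parts of the path are independent under $\mu^{x,y}$. So Lemma \ref{lem:exit}(2) gives, for a.e.\ $(x,y)$,
\begin{equation*}
k(x,y)\,k(1-x,y)\int F\,d\mu^{x,y}=\tfrac14\,\partial_n\phi_x(y)\,\partial_n\psi_x(y).
\end{equation*}
Hence the right-hand sides of \eqref{eq:ibpintro} and \eqref{eq:ibp} agree, and \eqref{eq:ibpintro} holds for such $F$.

By linearity and polynomial approximation in $C^1$ on a compact set, \eqref{eq:ibpintro} extends to $F(z)=f(z(x_1),\dots,z(x_m))$ with $f\in C^1(\R^{dm})$. Now let $F\in C_b^1(H)$, and let $\pi_m$ be the piecewise linear interpolation at $m$ equidistant inner points. The formula holds for $F\circ\pi_m$. For $z\in C_0$ we have, boundedly,
\begin{equation*}
F(\pi_mz)\to F(z),\qquad \partial_h(F\circ\pi_m)(z)=(DF(\pi_mz),\pi_mh)\to\partial_hF(z).
\end{equation*}
Both $\nu$ and $S$ are finite and carried by $\cC$, so dominated convergence gives \eqref{eq:ibpintro}. This is the identity in Theorem \ref{thm:rzz}(2) for $G=Fh$. It extends to all $G$ by linearity, whence $\Var(\rho)=|\sigma|(H)$.
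\end{proof}

\subsection{The Skorokhod Decomposition}
\begin{theorem}[Normal Reflection in Lipschitz Domains]\label{thm:decomp}
Let $O$ be a bounded Lipschitz domain. For $\nu$-a.e.\ $z$, the following holds under $P_z$. The process $u$ is continuous in $\cC$. There are a cylindrical Wiener process $W$ and a continuous increasing process $L$, with $dL$ carried by $\{t\mid u_t\in\cB\}$, such that for $h\in D(A)$, almost surely for all $t\geq0$,
\begin{equation}\label{eq:decomp}
(u_t-z,h)=\frac12\int_0^t(u_s,h'')\,ds+W_t(h)+\frac12\int_0^th(\ct(u_s))\cdot\mathbf n(u_s)\,dL_s .
\end{equation}
The Revuz measure of $L$ is $S$.
\end{theorem}
\begin{proof}
By Theorems \ref{thm:form} and \ref{thm:repr}, Theorem \ref{thm:rzz}(3) applies. The process is conservative, so the Revuz formula \cite[Theorem 5.1.3]{FOT11} gives
\begin{equation*}
E_\nu\int_0^tf(u_s)\,dL_s^{|\sigma|}=t\int f\,d|\sigma|\qquad\text{for Borel }f\ge0,
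\end{equation*}
where $E_\nu$ is the expectation under $P_\nu$. The choice $f=1_{H\setminus\cB}$ shows that $dL^{|\sigma|}$ is $P_\nu$-a.s.\ carried by $\{t\mid u_t\in\cB\}$. With $f=1_\cB\,(\ct(1-\ct))^{-1/2}$, define $L_t=\int_0^tf(u_s)\,dL_s^{|\sigma|}$. This functional has Revuz measure $S$, and $E_\nu L_t=t\,S(\cB)<\infty$. Inserting \eqref{eq:polar} into \eqref{eq:rzz} yields \eqref{eq:decomp}.
\end{proof}

\subsection{Approximation of Rough Domains}
The bound \eqref{eq:var} does not involve the Lipschitz constant of $O$. It therefore passes to limits of domains.

\begin{theorem}[A Harmonic Measure Criterion]\label{thm:rough}
Let the bounded domain $O$ be the union of increasing Lipschitz domains $O_j\ni0$, with surface measures $\sur_j$ and Poisson kernels $\varpi_j$. If $\sup_j\|\varpi_j\|_{L^2(\sur_j)}<\infty$, then $\Var(\rho)<\infty$. Consequently, the diffusion of Theorem \ref{thm:form} has a Skorokhod decomposition \eqref{eq:rzz}.
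\end{theorem}
\begin{proof}
Objects belonging to $O_j$ carry the index $j$. One radius $R$ serves for all $j$, and $\pp_j\ge\pp_1>0$. By \eqref{eq:var}, the vector measures $\sigma_j$ have uniformly bounded variation. Paths have compact range, so $\Gamma_j\uparrow\Gamma$, and $\rho_j\to\rho$ boundedly. For each $G$ admissible in the definition of $\Var$,
\begin{equation*}
\int D^*G\,\rho\,d\mu=\lim_j\int D^*G\,\rho_j\,d\mu\le\sup_j|\sigma_j|(H).
\end{equation*}
Hence $\Var(\rho)<\infty$, and Theorem \ref{thm:rzz} applies.
\end{proof}

\begin{remark}[Planar Domains]
Let $f$ map the unit disc $\mathbb D$ conformally onto a bounded domain $O$, with $f(0)=0$. For the domain $f(r\mathbb D)$, the squared $L^2$-norm of the Poisson kernel is
\begin{equation*}
\frac1{4\pi^2r}\int_0^{2\pi}|f'(re^{i\theta})|^{-1}d\theta .
\end{equation*}
So Theorem \ref{thm:rough} applies whenever $1/f'$ belongs to the Hardy space $\mathcal H^1$.

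For an example, let $f'(w)=1+\int\frac{\zeta+w}{\zeta-w}\,m(d\zeta)$, where $m$ is a singular probability measure on the circle with bounded logarithmic potential. Then $f$ is bounded, and $\operatorname{Re}f'>1$. Hence $f$ is univalent and $|1/f'|<1$. Since $m$ is singular, $f'\notin\mathcal H^1$, so $\partial O$ has infinite length \cite[Chapter 10]{Pom92}.
\end{remark}

\section{Strong Well-Posedness}
From now on, $O$ is a bounded Lipschitz domain which satisfies (E). Let $\cX_T$ be the set of continuous maps $X:[0,T]\to C_0$ with $X_0\in\cC$, equipped with the distance $\|\cdot\|_T$. Let $w:[0,T]\to C_0$ be continuous, and let $m$ be a finite $\R^d$-valued measure on $(0,T]\times(0,1)$. We write $\partial_tw=\frac12w''+m$ if
\begin{equation}\label{eq:weak}
(w_t-w_0,h)=\frac12\int_0^t(w_s,h'')\,ds+\int_{(0,t]\times(0,1)}h\cdot dm\qquad\text{for all }h\in D(A),\ t\le T.
\end{equation}
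Since $w$ is continuous, $|m|$ then charges no time slice $\{t\}\times(0,1)$.

\begin{definition}[Solutions]\label{def:sol}
A \emph{solution} on $[0,T]$ for the forcing $X\in\cX_T$ is a pair $(u,\eta)$ with the following properties.
\begin{enumerate}
\item The map $u:[0,T]\to\cC$ is continuous, and $u_0=X_0$.
\item $\eta$ is a finite $\R^d$-valued measure on $(0,T]\times(0,1)$, and $w=u-X$ satisfies $\partial_tw=\frac12w''+\eta$.
\item For $|\eta|$-a.e.\ $(t,x)$ we have $u_t(x)\in\partial O$ and $\frac{d\eta}{d|\eta|}(t,x)\in N(u_t(x))$.
\end{enumerate}
A \emph{solution of \eqref{eq:spde} from $z\in\cC$} is almost surely a solution, on every bounded time interval, for the forcing
\begin{equation*}
X^z_t=e^{-tA}z+\int_0^te^{-(t-s)A}\,dW_s .
\end{equation*}
\end{definition}

The measure $\eta$ is determined by $u$ and $X$, so we often omit it. The process $X^z$ is continuous in $C_0$ and solves the linear equation. Hence Theorem \ref{thm:decomp} provides a solution of \eqref{eq:spde} from $\nu$-a.e.\ $z$. The goal of this section is the following result, in which the total variation distance is the supremum over events.

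\begin{theorem}[Existence and Uniqueness]\label{thm:main}
Let $O$ be a bounded Lipschitz domain which satisfies \textup{(E)}, and let $W$ be a cylindrical Wiener process on $H$.
\begin{enumerate}
\item For every $z\in\cC$, equation \eqref{eq:spde} has a global solution $u^z$ from $z$ which is adapted to the filtration of $W$. Every other solution from $z$, adapted or not, is indistinguishable from $u^z$.
\item The family $(u^z)_{z\in\cC}$ is a Markov process with reversible measure $\nu$. For $\nu$-a.e.\ $z$, its law is that of the diffusion of Theorem \ref{thm:form}.
\item For every $t>0$, the law of $u^z_t$ is continuous in $z\in\cC$ with respect to total variation.
\end{enumerate}
\end{theorem}

\subsection{The Heat Potential of the Reflection Measure}
For a finite positive measure $\kappa$ on $(0,T]\times(0,1)$ which charges no time slice, let
\begin{equation*}
K_T(\kappa)=\sup_{t\le T,\ x\in(0,1)}\int_{(0,t)\times(0,1)}g_{t-s}(x,x')\,\kappa(ds,dx').
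\end{equation*}
The integral is lower semicontinuous in $x$. Hence $K_T(\kappa)$ is also the supremum of $\int_{(0,t]\times(0,1)}\varphi\,d\kappa$ over $t\le T$ and the functions
\begin{equation}\label{eq:test}
\varphi_s=e^{-(t-s)A}f,\qquad 0\le f\in C_c^\infty(0,1),\qquad\int_0^1f\,dx\le1 .
\end{equation}
These functions satisfy $\|\varphi_s\|_{L^1}\le1$ and, by the method of images, $\|\varphi_s'\|_{L^1}\le(t-s)^{-1/2}$. We repeatedly use the following estimate, which is proved in Lemma \ref{lem:energy}: if $\partial_tw=\frac12w''+m$ and $w\cdot m\le\kappa$ as measures, then
\begin{equation}\label{eq:energy}
\|w\|_T^2\le\|w_0\|^2+2K_T(\kappa).
\end{equation}

With $V$ and $\beta$ from Lemma \ref{lem:V}, we fix the constants
\begin{equation*}
\delta=\min\Big\{\frac\beta{32c_0},\ \frac\beta{2\operatorname{Lip}V},\ \frac12\dist(0,\partial O)\Big\},\qquad\delta_1=c_0\delta^2\le\frac\delta{32}.
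\end{equation*}
In expressions such as $\|X-z\|_T$, a path $z\in\cC$ is regarded as constant in time.

\begin{lemma}[A Priori Bounds]\label{lem:apriori}
For each $z\in\cC$ there is $T_*(z)>0$ with the following property. If $T\le T_*(z)$ and $\|X-z\|_T\le\delta_1$, then every solution for $X$ on $[0,T]$ satisfies
\begin{equation}\label{eq:apriori}
\|u-z\|_T\le\delta,\qquad K_T(|\eta|)\le\frac1{64c_0}.
\end{equation}
Moreover, $\eta$ is carried by $[0,T]\times J$ for a compact set $J\subset(0,1)$, and its total variation is at most $C$, where $J$ and $C$ depend only on $z$ and $O$. The time $T_*$ can be chosen constant on any given compact subset of $\cC$.
\end{lemma}
\begin{proof}
Choose a smooth $\ell:[0,1]\to\R^d$ with $|\ell|\le1$ and $\|\ell-V\circ z\|\le\beta/2$. Choose $T_*\le1$ with
\begin{equation*}
2\sqrt{T_*}\,\|\ell'\|+\tfrac12T_*\|\ell''\|\le1 .
\end{equation*}
Finitely many functions $\ell$ suffice for a compact set of paths $z$, which proves the last claim.

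Let $w=u-X$ and $v=d\eta/d|\eta|$. Let $T'\le T$ be maximal with $\|u-z\|_{T'}\le\delta$. For $|\eta|$-a.e.\ $(t,x)$ with $t\le T'$, Lemma \ref{lem:V} gives
\begin{equation*}
\ell(x)\cdot v(t,x)\ge V(u_t(x))\cdot v(t,x)-\delta\operatorname{Lip}V-\beta/2\ge\beta .
\end{equation*}
We test the equation for $w$ with $\varphi\,\ell$, where $\varphi$ is as in \eqref{eq:test} and $t\le T'$. Since $\partial_s\varphi=-\frac12\varphi''$ and $w_0=0$,
\begin{equation*}
\beta\int\varphi\,d|\eta|\le\int\varphi\,\ell\cdot d\eta=(w_t,f\ell)-\int_0^t\big(w_s,\varphi_s'\ell'+\tfrac12\varphi_s\ell''\big)\,ds\le2\|w\|_{T'} .
\end{equation*}
Therefore
\begin{equation}\label{eq:kato}
K_{T'}(|\eta|)\le\frac2\beta\,\|w\|_{T'} .
\end{equation}

On the other hand, \eqref{eq:prox} with $y=z(x)$ shows that, $|\eta|$-a.e.\ up to time $T'$,
\begin{equation*}
w\cdot v=(u-z)\cdot v+(z-X)\cdot v\le c_0\delta^2+\delta_1=2c_0\delta^2 .
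\end{equation*}
So \eqref{eq:energy} gives $\|w\|_{T'}^2\le4c_0\delta^2K_{T'}(|\eta|)$. Together with \eqref{eq:kato}, we obtain
\begin{equation*}
\|w\|_{T'}\le\frac{8c_0\delta^2}\beta\le\frac\delta4 .
\end{equation*}
Hence $\|u-z\|_{T'}\le\delta/2$, and $T'=T$ by continuity. Now \eqref{eq:kato} gives $K_T(|\eta|)\le\delta/(2\beta)\le1/(64c_0)$.

Finally, $\eta$ is carried by $[0,T]\times J$ with $J=\{x\mid\dist(z(x),\partial O)\le\delta\}$. This is a compact subset of $(0,1)$, because $\delta<\dist(0,\partial O)$. Integrating the heat potential at time $T$ against $\sin(\pi x)$ yields
\begin{equation*}
\int e^{-\pi^2(T-s)/2}\sin(\pi x')\,|\eta|(ds,dx')\le K_T(|\eta|),
\end{equation*}
which bounds the total variation.
\end{proof}

For a bounded measurable function $b$ on $[0,T]\times[0,1]$, let $(\mathcal Gb)_t=\int_0^te^{-(t-s)A}b_s\,ds$.

\begin{lemma}[Stability]\label{lem:stab}
Let $z\in\cC$ and $T\le T_*(z)$. Let $(u,\eta)$ and $(\tilde u,\tilde\eta)$ be solutions on $[0,T]$ for forcings $X$ and $\tilde X$ within distance $\delta_1$ of $z$. Then
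\begin{equation}\label{eq:holder}
\|u-\tilde u\|_T\le2\|X-\tilde X\|_T+\big(\|X-\tilde X\|_T/c_0\big)^{1/2}.
\end{equation}
If $X-\tilde X=\mathcal Gb$, then
\begin{equation}\label{eq:drift}
\|u-\tilde u\|_t\le3\int_0^t\|b_s\|\,ds\qquad\text{for all }t\le T .
\end{equation}
\end{lemma}
\begin{proof}
Let $\kappa=|\eta|+|\tilde\eta|$. Applying \eqref{eq:prox} once at $u$ and once at $\tilde u$, and using \eqref{eq:apriori}, we get
\begin{equation}\label{eq:semimon}
(u-\tilde u)\cdot(\eta-\tilde\eta)\le c_0|u-\tilde u|^2\,\kappa,\qquad 2c_0K_T(\kappa)\le\tfrac1{16}.
\end{equation}
The function $w=(u-\tilde u)-(X-\tilde X)$ satisfies $w_0=0$ and $\partial_tw=\frac12w''+\eta-\tilde\eta$. By \eqref{eq:energy} and \eqref{eq:semimon},
\begin{equation*}
\|w\|_T^2\le\tfrac1{16}\big(\|u-\tilde u\|_T^2+\|X-\tilde X\|_T/c_0\big).
\end{equation*}
Taking square roots and using $\|u-\tilde u\|_T\le\|w\|_T+\|X-\tilde X\|_T$ gives \eqref{eq:holder}.

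If $X-\tilde X=\mathcal Gb$, we apply \eqref{eq:energy} to $u-\tilde u$ itself, with $m=\eta-\tilde\eta+b\,ds\,dx$. This yields
\begin{equation*}
\|u-\tilde u\|_t^2\le\tfrac1{16}\|u-\tilde u\|_t^2+2\|u-\tilde u\|_t\int_0^t\|b_s\|\,ds ,
\end{equation*}
and \eqref{eq:drift} follows.
\end{proof}

\subsection{The Skorokhod Map}
We now use the Skorokhod decomposition to solve the deterministic problem.

\begin{proposition}[Local Existence]\label{prop:local}
Let $z\in\cC$, $T\le T_*(z)$ and $X\in\cX_T$ with $\|X-z\|_T<\delta_1$. Then there is exactly one solution for $X$ on $[0,T]$.
\end{proposition}
\begin{proof}
Uniqueness follows from \eqref{eq:holder}.

We claim that the forcings which admit a solution are dense in $\cX_T$. By Theorem \ref{thm:decomp} and Lemma \ref{lem:V}, there is a dense set of $z'\in\cC$ for which almost every sample of $X^{z'}$ admits a solution. Every smooth $Y$ with compact support in $(0,T]\times(0,1)$ equals $\mathcal G(\partial_tY-\frac12Y'')$. It therefore lies in the Cameron--Martin space of the stochastic convolution. Hence the law of $X^{z'}$ has full support in $\{Y\in\cX_T\mid Y_0=z'\}$, and the claim follows.

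Take $X^j\to X$ with $\|X^j-z\|_T\le\delta_1$ and with solutions $(u^j,\eta^j)$. By \eqref{eq:holder}, $u^j$ converges uniformly to some continuous $u:[0,T]\to\cC$. By Lemma \ref{lem:apriori}, the vector measures $\eta^j$ have uniformly bounded variation and are carried by the compact set $[0,T]\times J$. Along a subsequence, $\eta^j\to\eta$ and $|\eta^j|\to\kappa$ weakly on this set, and $|\eta|\le\kappa$.

Equation \eqref{eq:weak} passes to the limit, with $(0,t]$ replaced by $[0,t]$, at $t=T$ and at every $t$ whose time slice is $\kappa$-null. By right-continuity it then holds for all $t$. The case $t=0$ shows that $\eta$ does not charge the initial slice. This proves (2) in Definition \ref{def:sol}.

It remains to check (3). Since $\int\dist(u^j,\partial O)\,d|\eta^j|=0$, the measure $\kappa$ is carried by $\{u\in\partial O\}$. For each $y\in\Ob$, the inequality $(u^j-y)\cdot\eta^j\le c_0|u^j-y|^2|\eta^j|$ passes to the limit. Using a countable dense set of $y$, we find that $v=d\eta/d\kappa$ satisfies
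\begin{equation*}
(u-y)\cdot v\le c_0|u-y|^2\qquad\text{for all }y\in\Ob,\quad\kappa\text{-a.e.}
\end{equation*}
So $v/|v|\in N(u)$ wherever $v\neq0$, that is, $|\eta|$-a.e.
\end{proof}

Continuing a solution beyond time $s$ is equivalent to solving the problem for the restarted forcing
\begin{equation}\label{eq:restart}
X^{(s)}_t=X_{s+t}+e^{-tA}(u_s-X_s),\qquad X_0^{(s)}=u_s .
\end{equation}

\begin{proposition}[Maximal Solutions]\label{prop:max}
Let $X:[0,\infty)\to C_0$ be continuous with $X_0\in\cC$. There is $\zeta(X)\in(0,\infty]$ such that a solution on $[0,T]$ exists if and only if $T<\zeta(X)$, and this solution is unique. The set of forcings in $\cX_T$ which admit a solution is open, and on this set $u$ depends continuously on the forcing.
\end{proposition}
\begin{proof}
For small $t$, the forcing $X^{(s)}_t$ stays within distance $\delta_1/2$ of $u_s$. By Proposition \ref{prop:local}, a solution on $[0,s]$ therefore has a unique continuation to a slightly longer interval. This gives uniqueness and the existence of $\zeta(X)$.

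Let $u$ be the solution for $X\in\cX_T$. The set $\{u_s\mid s\le T\}$ is compact, so a single time $T_*$ serves for all of its elements. Moreover,
\begin{equation*}
X^{(s)}_t-u_s=X_{s+t}-X_s+(e^{-tA}-1)(u_s-X_s)
\end{equation*}
tends to zero as $t\downarrow0$, uniformly in $s$. Choose a partition $0=s_0<\dots<s_m=T$ with mesh at most $T_*$ such that $\|X^{(s_i)}-u_{s_i}\|_{s_{i+1}-s_i}\le\delta_1/2$ for all $i<m$.

Let $X^j\to X$ in $\cX_T$. Suppose that the solutions $u^j$ exist on $[0,s_i]$ for large $j$ and converge uniformly to $u$ there. Then the forcings restarted at $s_i$ converge. By Proposition \ref{prop:local} and \eqref{eq:holder}, the same holds on $[0,s_{i+1}]$. Induction on $i$ proves the remaining claims.
\end{proof}

\subsection{Global Existence}
Let $\zeta^z=\zeta(X^z)$. Let $u^z_t$ be the solution for $X^z$ if $t<\zeta^z$, and a cemetery point $\dagger$ otherwise. By Proposition \ref{prop:max}, $u^z_t$ is a measurable function of $z$ and of $W|_{[0,t]}$.

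\begin{lemma}[Coupling]\label{lem:coupling}
For every $t>0$, the law of $u_t^z$ on $\cC\cup\{\dagger\}$ is continuous in $z\in\cC$ with respect to total variation.
\end{lemma}
\begin{proof}
Fix $z\in\cC$ and $\eps>0$. Choose $T\le\min\{t,T_*(z)\}$ so small that the stopping time
\begin{equation*}
\vartheta=T\wedge\inf\{s\mid\|X^z_s-z\|\ge\delta_1/3\}
\end{equation*}
equals $T$ with probability at least $1-\eps$. Write $(u,\eta)$ for the solution from $z$, which exists on $[0,\vartheta]$. Let $z'\in\cC$ with $0<\theta:=\|z'-z\|\le\delta_1/6$.

\emph{Step 1: a controlled solution.} If $|b|\le2\theta/T$, then
\begin{equation*}
\|X^{z'}+\mathcal Gb-z\|_\vartheta\le\delta_1/3+\theta+2\theta<\delta_1 .
\end{equation*}
So there is a solution $v[b]$ on $[0,\vartheta]$ for the forcing $X^{z'}+\mathcal Gb$, and it is adapted if $b$ is. Let $\Pi$ be the projection of $\R^d$ onto the closed ball of radius $2\theta/T$ around the origin. Define $b^0=0$ and
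\begin{equation*}
b^{j+1}_s(x)=\Pi\Big(\frac{u_s(x)-v[b^j]_s(x)}{T-s}\Big)\quad\text{for }s<\vartheta,\qquad b^{j+1}_s=0\quad\text{for }s\ge\vartheta .
\end{equation*}
By \eqref{eq:drift}, for $s<\vartheta$ and $j\ge1$,
\begin{equation*}
\|v[b^{j+1}]-v[b^j]\|_s\le3\int_0^s\frac{\|v[b^j]-v[b^{j-1}]\|_r}{T-r}\,dr .
\end{equation*}
By the usual Picard argument, $b^j$ converges locally uniformly on $[0,\vartheta)$ to an adapted function $b$ with $|b|\le2\theta/T$. Then $\mathcal Gb^j\to\mathcal Gb$ uniformly, and \eqref{eq:holder} gives $v[b^j]\to v:=v[b]$. Hence $b_s=\Pi((u_s-v_s)/(T-s))$ for $s<\vartheta$. Let $\tilde\eta$ be the reflection measure of $v$.

\emph{Step 2: the two solutions meet.} Put $w_s=\frac T{T-s}(v_s-u_s)$, so that $\|w_0\|=\theta$. Let $s_1<\vartheta$ be any time with $\|w\|_{s_1}\le2\theta$. On $[0,s_1]$ the projection is inactive, so $b_s=(u_s-v_s)/(T-s)$ and
\begin{equation*}
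\partial_sw=\tfrac12w''+\tfrac T{T-s}(\tilde\eta-\eta).
\end{equation*}
By \eqref{eq:semimon}, we have $w\cdot\frac T{T-s}(\tilde\eta-\eta)\le c_0|w|^2(|\eta|+|\tilde\eta|)$. So \eqref{eq:energy} gives
\begin{equation*}
\|w\|_{s_1}^2\le\theta^2+\tfrac1{16}\|w\|^2_{s_1},
\end{equation*}
and hence $\|w\|_{s_1}\le\frac32\theta$. By continuity, $\|w_s\|\le2\theta$ for all $s<\vartheta$. In particular, $v_T=u_T$ on $\{\vartheta=T\}$.

\emph{Step 3: change of measure.} Let $W'=W+\int_0^\cdot b_s\,ds$. We have $\int_0^\infty\|b_s\|_H^2\,ds\le4\theta^2/T$. By Girsanov's theorem and Pinsker's inequality, the laws of $W'$ and $W$ are at total variation distance at most $\theta/\sqrt T$.

On $\{\vartheta=T\}$, the solution from $z'$ driven by $W'$ equals $v$ on $[0,T]$. By Step 2 and \eqref{eq:restart}, it equals $u^z$ from time $T$ on, and it has the same lifetime. So the laws of $u^{z'}_t$ and $u^z_t$ are at distance at most $\eps+\theta/\sqrt T$. Now let $\theta\downarrow0$, and then $\eps\downarrow0$.
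\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Theorem \ref{thm:decomp}, we have $\Prob(\zeta^z>t)=1$ for $\nu$-a.e.\ $z$, and hence for a dense set of $z\in\cC$ by Lemma \ref{lem:V}. By Lemma \ref{lem:coupling}, this probability is continuous in $z$. Therefore $\zeta^z=\infty$ almost surely, for every $z\in\cC$. Uniqueness is part of Proposition \ref{prop:max}. This proves (1), and (3) is now Lemma \ref{lem:coupling}.

For $X=X^z$, the restarted forcing \eqref{eq:restart} is the forcing built from $u_s^z$ and the increments of $W$ after time $s$. This gives the Markov property. By uniqueness, for $\nu$-a.e.\ $z$ the diffusion of Theorem \ref{thm:decomp} is the solution from $z$ driven by its own Wiener process. That diffusion is symmetric with respect to $\nu$, so (2) follows.
\end{proof}

\subsection{Invariant Measures}
For $\gamma\in\pi_1(\Ob,0)$, let $\cC_\gamma\subset\cC$ be the corresponding homotopy class of loops. The set $\Ob$ is a compact topological manifold with boundary, and hence a neighborhood retract. So loops which are uniformly close are homotopic, and each $\cC_\gamma$ is open and path-connected. By Lemma \ref{lem:V}, we can define $\nu_\gamma=\nu(\,\cdot\mid\cC_\gamma)$, and its support is $\cC_\gamma$.

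\begin{corollary}[Ergodicity on Homotopy Classes]\label{cor:erg}
For every $z\in\cC_\gamma$, the law of $u^z_t$ converges to $\nu_\gamma$ in total variation as $t\to\infty$. The invariant probability measures are exactly the mixtures of the measures $\nu_\gamma$.
\end{corollary}
\begin{proof}
The map $t\mapsto u_t^z$ is a homotopy, so the solution stays in $\cC_\gamma$. Hence the transition semigroup $(\mathcal P_t)$ is self-adjoint on $L^2(\nu_\gamma)$. By Theorem \ref{thm:main}(3), $\mathcal P_11_E$ is continuous for every Borel set $E$.

If $\mathcal P_11_E=1_E$ holds $\nu_\gamma$-a.e., then this continuous function takes only the values $0$ and $1$ on the connected set $\cC_\gamma$, so it is constant there. Thus $\nu_\gamma$ is ergodic. By the spectral theorem, $\mathcal P_tf\to\int f\,d\nu_\gamma$ in $L^2(\nu_\gamma)$. By density, the same convergence holds in $L^1(\nu_\gamma)$ for all $f\in L^1(\nu_\gamma)$.

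If $\nu_\gamma(E)=0$, then $\mathcal P_11_E$ vanishes $\nu_\gamma$-a.e., and hence everywhere on $\cC_\gamma$. So the law of $u_1^z$ has a density $f$ with respect to $\nu_\gamma$. By symmetry, the law of $u^z_{1+t}$ has the density $\mathcal P_tf$, which tends to $1$ in $L^1(\nu_\gamma)$. Finally, an invariant probability measure $m$ satisfies $m=\lim_{t\to\infty}m\mathcal P_t=\sum_\gamma m(\cC_\gamma)\,\nu_\gamma$.
\end{proof}

For example, in a planar annulus there is exactly one ergodic invariant measure for each winding number.

\begin{remark}[Limitations and Open Problems]
Without (E), we obtain existence for $\nu$-a.e.\ initial string but no uniqueness statement. Domains with re-entrant corners are the first open case. Under (E), we do not know whether $\zeta(X)=\infty$ for every continuous forcing $X$. Our proof of global existence uses the invariant measure, so it does not cover multiplicative noise. It is also open whether the condition in Theorem \ref{thm:rough} is necessary for a Skorokhod decomposition.
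\end{remark}

\appendix
\section{An Energy Estimate}

\begin{lemma}\label{lem:energy}
Let $w:[0,T]\to C_0$ be continuous with $\partial_tw=\frac12w''+m$ in the sense of \eqref{eq:weak}. Let $\kappa$ be a finite positive measure which charges no time slice and satisfies $w\cdot m\le\kappa$. Then \eqref{eq:energy} holds.
\end{lemma}
\begin{proof}
Let $w^\eps=e^{-\eps A}w$. Testing \eqref{eq:weak} with $g_\eps(x,\cdot)$ gives
\begin{equation*}
w^\eps_t(x)=w_0^\eps(x)+\frac12\int_0^t(w^\eps_s)''(x)\,ds+\int_{(0,t]\times(0,1)}g_\eps(x,x')\,m(ds,dx').
\end{equation*}
So $w^\eps$ is smooth in $x$, and it is continuous and of bounded variation in $t$. Let $\varphi$ be as in \eqref{eq:test}. We apply the chain rule to $s\mapsto\int_0^1|w^\eps_s|^2\varphi_s\,dx$ and use
\begin{equation*}
w^\eps\cdot(w^\eps)''\le\tfrac12(|w^\eps|^2)'',\qquad\partial_s\varphi=-\tfrac12\varphi''.
\end{equation*}
Both $|w^\eps_s|^2$ and $\varphi_s$ vanish at the endpoints, so integration by parts produces no boundary terms. We obtain
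\begin{equation*}
\int_0^1|w_t^\eps|^2f\,dx\le\int_0^1|w_0^\eps|^2\varphi_0\,dx+2\int_{(0,t]\times(0,1)}e^{-\eps A}(\varphi_sw_s^\eps)\cdot dm .
\end{equation*}
The sets $\{w_s\mid s\le t\}$ and $\{\varphi_sw_s\mid s\le t\}$ are compact in $C_0$. Hence $w^\eps\to w$ and $e^{-\eps A}(\varphi w^\eps)\to\varphi w$ uniformly as $\eps\downarrow0$. It follows that
\begin{equation*}
\int_0^1|w_t|^2f\,dx\le\|w_0\|^2+2\int_{(0,t]\times(0,1)}\varphi\,d\kappa\le\|w_0\|^2+2K_T(\kappa).
\end{equation*}
Taking the supremum over $f$ and $t\le T$ gives \eqref{eq:energy}.
\end{proof}

\end{document}
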